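\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Counting $\SU(2)$ representations of Dehn surgeries without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the number of irreducible $\SU(2)$ representations of a Dehn surgery on a knot in $S^3$, without assuming that any representation is nondegenerate. If the surgery is not an instanton L-space, the bound depends only on the slope, and it tends to infinity along every bounded sequence of distinct slopes. In particular, outside a discrete set of slopes, every $\SU(2)$-abelian surgery is an instanton L-space. We treat L-space surgeries by localizing the Casson-Lin invariant.
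\end{abstract}
\maketitle

\section{Introduction}

Lin~\cite{Lin}, Herald~\cite{Herald} and Heusener-Kroll~\cite{HK} counted, with signs, the irreducible $\SU(2)$ representations of a knot group with a prescribed meridional trace. Up to sign, the answer is half the Levine-Tristram signature. B\'enard and Conway~\cite{BC} extended this count to links; see also~\cite{LS}. All these invariants are defined only away from the zeros of the Alexander polynomial. At a zero, an abelian representation can be a limit of irreducible ones, and for knots this does happen whenever the signature jumps.

The same zeros obstruct the study of closed manifolds. Write $\nu(Y)\in\mathbb{N}\cup\{\infty\}$ for the number of conjugacy classes of irreducible representations $\pi_1(Y)\to\SU(2)$, and call $Y$ \emph{$\SU(2)$-abelian} if $\nu(Y)=0$. A rational homology sphere is an \emph{instanton L-space} if its framed instanton homology satisfies $\dim_\C I^\#(Y)=|H_1(Y)|$. Kronheimer and Mrowka~\cite{KM1} proved that $\nu(S^3_r(K))>0$ when $K$ is nontrivial and $|r|\le 2$. For larger slopes, the main tool is a theorem of Baldwin and Sivek~\cite[Theorem 4.6]{BS1}: an $\SU(2)$-abelian rational homology sphere is an instanton L-space, \emph{provided that its abelian representations are nondegenerate}. For $S^3_{p/q}(K)$, this proviso means that $\Delta_K$ does not vanish at certain $p$-th roots of unity. It is automatic if $p$ is a prime power or twice a prime power. The results of~\cite{BS3,BLSY,LY2,GME} on $\SU(2)$-abelian surgeries accordingly assume nondegeneracy or restrict the numerator. To deduce from Floer homology that $\nu$ is large, rather than merely positive, one usually assumes that the irreducible representations are nondegenerate too.

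\medbreak
Our first aim is a lower bound for $\nu$ that needs neither assumption. Given a nonzero slope $r=p/q$ in lowest terms, with $q>0$, set
$$N(r)=\begin{cases}|p|&\text{if $p$ is odd,}\\ |p|/2&\text{if $p$ is even.}\end{cases}$$
Let $Q(r)$ be the largest prime power dividing $N(r)$, with $Q(r)=1$ if $N(r)=1$.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot and let $r\neq0$ be a rational number. If $S^3_r(K)$ is not an instanton L-space, then
$$\nu(S^3_r(K))\ \ge\ \frac12\left(\frac{Q(r)}{|r|}-r^2-1\right).$$
\end{theorem}

The right hand side does not involve the knot. It tends to infinity along every bounded sequence of distinct slopes. Indeed, if $|r|\le R$ and $Q(r)/|r|\le C$, then $Q(r)\le CR$ bounds $p$, and $|r|\ge 1/C$ then bounds $q$. The theorem applies to all nonzero surgeries on a knot that is not fibered, or not prime, since such knots have no instanton L-space surgeries~\cite{BS3,LY1}.

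In particular, the nondegeneracy proviso can be dropped for almost all slopes.

\begin{corollary}\label{cor:main}
Suppose that $Q(r)>|r|^3+|r|$; this excludes only finitely many slopes in each bounded interval. If $K$ is nontrivial and $S^3_r(K)$ is $\SU(2)$-abelian, then $S^3_r(K)$ is an instanton L-space. Hence $K$ is fibered, $K$ or its mirror is strongly quasipositive, and $|r|\ge 2g(K)-1$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} gives no information when $Q(r)\le |r|^3+|r|$, and in particular at integer slopes. We do not decide whether a degenerate $\SU(2)$-abelian surgery with such a slope must be an instanton L-space.
\end{remark}

Our second aim is to treat the remaining surgeries. Recall that $K$ is an \emph{instanton L-space knot} if some positive surgery on $K$ is an instanton L-space. For these knots we use the Casson-Lin invariant.

\begin{theorem}\label{thm:Lspace}
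For every $g\ge1$ there are a closed discrete set $F_g\subset\R$ and a constant $c_g>0$ with the following property. If $K$ is an instanton L-space knot of genus $g$ and $r=p/q>0$, then
$$\nu(S^3_r(K))\ \ge\ c_g\,q\,\min\{1,\dist(r,F_g)\}-\tfrac12 .$$
\end{theorem}

Together, the two theorems give a statement about all knots at once.

\begin{theorem}\label{thm:uniform}
There is a closed discrete set $F\subset\R$ with the following property. Let $K_i$ be any nontrivial knots, and let $r_i$ be distinct slopes converging to a point of $\R\setminus F$. Then $\nu(S^3_{r_i}(K_i))\to\infty$. In particular, the set of all slopes of $\SU(2)$-abelian surgeries on nontrivial knots has only finitely many accumulation points in each bounded interval.
\end{theorem}

\begin{remark}
For a \emph{fixed} nontrivial knot, Sivek and Zentner~\cite{SZ} showed that the $\SU(2)$-abelian slopes have at most one accumulation point. In Theorem~\ref{thm:uniform} the knots vary and their genera may be unbounded. The set $F$ cannot be dispensed with: it must contain $\pm ab$ for all coprime $a,b\ge2$, because $(ab+1/k)$-surgery on the torus knot $T_{a,b}$ is a lens space. We do not know whether these are the only points needed.
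\end{remark}

We now describe the proof of Theorem~\ref{thm:main}. The surgery relation defines a line in the pillowcase, which the two vertical edges cut into $q$ parallel strands. Each strand is the equation of a holonomy perturbation on one fixed integer surgery. If a strand carries no irreducible representation, then the perturbed Chern-Simons functional has only abelian critical points, and their critical values are explicit. These points may be degenerate, and we do not analyze them. Instead we follow the levels at which Floer homology classes appear. These levels move by at most $2/q$ from one strand to the next, so they stay attached to a given abelian point as it slides along. We slide that point to a root of unity of prime power order, where $\Delta_K$ cannot vanish.

Several ingredients are borrowed. Holonomy perturbations along the dual knot are due to Floer; see~\cite{BD}. Their use in the pillowcase comes from~\cite{KM1} and was developed in~\cite{Zentner,SZ,LPZ}. Min-max levels of Floer classes come from symplectic topology~\cite{Viterbo,Schwarz} and were brought to instanton theory in~\cite{Daemi,NST}. Our formula for the critical values is a variant of that of Kirk and Klassen~\cite{KK}. The new steps are the transport of levels from strand to strand, and a perturbation on $T^3$ which prevents framed instanton homology from halving the period of the Chern-Simons functional.

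\medbreak
The plan is the following. Section~\ref{sec:pillow} introduces the strands of a slope, and Section~\ref{sec:spectral} collects what we need from instanton homology. Section~\ref{sec:pert} determines the critical points of our perturbations. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}, and Theorems~\ref{thm:Lspace} and~\ref{thm:uniform} in Section~\ref{sec:CL}.

\section{$\SU(2)$ representations and the pillowcase}\label{sec:pillow}

This section translates a bound on $\nu$ into a statement about lines in the plane. Subsection~\ref{sub:coords} fixes coordinates and Subsection~\ref{sub:strands} defines the strands.

\subsection{Peripheral coordinates}\label{sub:coords}
We recall here the usual coordinates on representations of a knot group; see~\cite{KM1,SZ}.
\medbreak
Let $M$ be the exterior of $K$, with meridian $\mu$ and Seifert longitude $\lambda$, and let $\rho\colon\pi_1(M)\to\SU(2)$ be a representation. If $\rho(\mu)=\pm1$, then $\rho$ is central. Otherwise there are unique $x\in(0,1)$ and $y\in\R/2\Z$ such that, after conjugation,
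$$\rho(\mu)=\diag(e^{i\pi x},e^{-i\pi x}),\qquad \rho(\lambda)=\diag(e^{i\pi y},e^{-i\pi y}).$$
For each $x$ there is one abelian conjugacy class $\rho_x$, and it has $y=0$. We call $x\in(0,1)$ a \emph{root} if $\Delta_K(e^{2\pi ix})=0$.

\begin{lemma}\label{lem:basic}
The following assertions hold.
\begin{enumerate}
\item A rational number whose denominator is a prime power is not a root.
\item If $x$ is not a root, then $H^1(M;\C_{\omega})=0$ for $\omega=e^{2\pi ix}$, and $\rho_x$ is not a limit of irreducible representations.
\item There is an $\eta_0>0$ such that every irreducible representation has $\eta_0<x<1-\eta_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a prime $\ell$, the $\ell^e$-th cyclotomic polynomial takes the value $\ell$ at $1$, whereas $\Delta_K(1)=1$. This gives (1). Assertion (2) goes back to Burde and de Rham; see~\cite[Section 2]{BC}.

For (3), take a diagram with $c$ crossings. The Wirtinger generators act on $\R^3$ as rotations by $2\pi x$ about unit vectors $v_1,\dots,v_c$. Let $d$ be the diameter of this set of vectors. By the Wirtinger relations, the vectors of two consecutive arcs are at distance at most $2d\sin(\pi x)$. Hence $d\le 2cd\sin(\pi x)$. If $2c\sin(\pi x)<1$, then $d=0$ and the representation is abelian.
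\end{proof}

\subsection{The strands of a slope}\label{sub:strands}
Replacing $K$ by its mirror if necessary, we assume from now on that $r=p/q>0$. We write $N=N(r)$ and $Q=Q(r)$, and we set
$$\delta=r/N.$$
Thus $\delta=1/q$ if $p$ is odd and $\delta=2/q$ if $p$ is even. In both cases $2\in\delta\Z$.

\begin{definition}
The \emph{strand} of height $b\in\delta\Z$ is the line $y=b-rx$. We say that $b$ is \emph{occupied} if some irreducible representation of $\pi_1(M)$ satisfies $y+rx\equiv b \bmod 2$, and \emph{free} otherwise.
\end{definition}

\begin{lemma}\label{lem:occupied}
At most $2\nu(S^3_r(K))$ classes in $\delta\Z/2\Z$ are occupied.
\end{lemma}
\begin{proof}
If $\rho$ satisfies $y+rx\in\delta\Z$, then $px+qy$ is an integer, which is even when $p$ is even. Hence $\rho(\mu^p\lambda^q)=\pm1$, and the minus sign can only occur for odd $p$. So either $\rho$ or its twist by the character $\mu\mapsto-1$ descends to $\pi_1(S^3_r(K))$. Each irreducible conjugacy class of the surgery arises in this way from at most two classes $\rho$.
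\end{proof}

\section{Spectral values in instanton homology}\label{sec:spectral}

In Subsection~\ref{sub:filtration} we attach real numbers to the classes of instanton homology. In Subsection~\ref{sub:Lspace} we quote the facts on L-space knots that we use. All homology groups have complex coefficients.

\subsection{The Chern-Simons filtration}\label{sub:filtration}
Our references for the analysis are~\cite[Chapter 5]{Donaldson} and~\cite[Section 3]{KM2}, together with~\cite[Section 4]{LPZ} for perturbations that are not small.
\medbreak
Let $Z$ be a closed oriented connected $3$-manifold with a $\operatorname{U}(2)$ bundle whose first Chern class is odd on some surface. Let $\cA$ be the space of connections with a fixed determinant, $\cG$ the determinant one gauge group, and $\cG_0$ its identity component. We write $\cS\colon\cA/\cG_0\to\R$ for \emph{twice} the Chern-Simons functional, so that a generator of $\cG/\cG_0\cong\Z$ shifts $\cS$ by $2$.

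We call a holonomy perturbation $h\colon\cA/\cG\to\R$ \emph{good} if all critical points of $\cS+h$ are irreducible. We call it \emph{regular} if, in addition, the critical points are nondegenerate and the moduli spaces of trajectories are regular. Every good $h$ is a limit of regular perturbations $h_i$ in the Banach norm of~\cite{KM2}, and hence uniformly. Any sequence of critical points of $\cS+h_i$ then subconverges in $\cA/\cG$ to a critical point of $\cS+h$.

For regular $h$, the critical points in $\cA/\cG_0$ generate a complex $C_*(h)$. It is $\Z$-graded by the spectral flow from a fixed reference operator, and $\cG/\cG_0$ shifts degrees by multiples of $8$. The generators of degrees $0,\dots,7$ therefore correspond bijectively to the critical points in $\cA/\cG$. The homology groups $H_d$ do not depend on $h$, and the instanton homology of $Z$ is $I(Z)=H_0\oplus\dots\oplus H_7$.

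The generators with $\cS+h\le a$ span a subcomplex $C^{\le a}_*(h)$. For $0\le d\le7$ and $1\le i\le\dim H_d$, consider the least $a$ for which $H_d(C_*^{\le a}(h))\to H_d$ has rank at least $i$. We enumerate the pairs $(d,i)$ once and for all, and obtain the \emph{spectral values}
$$c_1(h),\dots,c_D(h),\qquad D=\dim I(Z).$$

\begin{lemma}\label{lem:monotone}
For regular $h$ and $h'$, we have $c_k(h')-c_k(h)\le\sup(h'-h)$ for every $k$.
\end{lemma}
\begin{proof}
The continuation isomorphism preserves degrees. It counts solutions of $\dot A=-\operatorname{grad}(\cS+h_t)$, where $h_t=(1-\beta(t))h+\beta(t)h'$ and $\beta$ increases from $0$ to $1$ over a compact interval. These solutions are irreducible because their limits are. Transversality is achieved by adding to $h_t$ an arbitrarily small perturbation, compactly supported in $t$. Along a solution,
$$\frac{d}{dt}(\cS+h_t)(A(t))=-\|\dot A\|^2+(\partial_th_t)(A(t)).$$
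So, for any $\epsilon>0$, we can arrange that the continuation map raises the filtration by at most $\sup(h'-h)+\epsilon$. The lemma follows.
\end{proof}

By Lemma~\ref{lem:monotone}, each $c_k$ is $1$-Lipschitz for the uniform norm. It therefore extends to all uniform limits of good perturbations, and the lemma remains true for these.

\begin{lemma}\label{lem:spectral}
Let $h$ be a good perturbation.
\begin{enumerate}
\item Each $c_k(h)$ is a critical value of $\cS+h$.
\item Let $U\subset\R/2\Z$ be an open arc whose endpoints are not critical values. Suppose that the critical points in $\cA/\cG$ with value in $U$ form two $2$-spheres, both nondegenerate in the Morse-Bott sense. Then $c_k(h)\in U$ for at most four indices $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $h$ is regular. At each level $a$, the rank of $H_d(C^{\le a}_*)\to H_d$ jumps by at most the number of generators of degree $d$ and value $a$. So the spectral values are critical values, and the number of $k$ with $c_k(h)\in U$ is at most the number of critical points in $\cA/\cG$ with value in $U$. Assertion (1) for good $h$ follows by compactness.

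For (2) we argue as in~\cite[Section 4]{BS1}. Holonomy perturbations restrict to a dense set of smooth functions on any compact manifold of irreducible connections. Choose one, $\phi$, whose restriction to each sphere is a Morse function with two critical points. For small $\epsilon>0$, the functional $\cS+h+\epsilon\phi$ has exactly four critical points with value in $U$, and they are nondegenerate. This persists under a much smaller perturbation which makes $h+\epsilon\phi$ regular. Now let $\epsilon$ tend to $0$.
\end{proof}

\subsection{Framed instanton homology of surgeries}\label{sub:Lspace}
Let $w$ be a curve in a closed $3$-manifold $Y$, and equip $Y\#T^3$ with the bundle whose first Chern class is dual to the union of $w$ and a circle factor of $T^3$. The framed instanton homology of $(Y,w)$ satisfies
\begin{equation}\label{eq:framed}
\dim I(Y\#T^3)=2\dim I^\#(Y,w),
\end{equation}
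and $\dim I^\#(Y,w)\ge|H_1(Y)|$ when $Y$ is a rational homology sphere~\cite{Scaduto}.

\begin{theorem}[{\cite[Theorem 1.15]{BS3}, \cite[Theorems 1.1 and 1.18]{BS2}, \cite[Theorem 1.9]{LY1}}]\label{thm:quoted}
Let $K$ be an instanton L-space knot of genus $g\ge1$. Then $K$ is fibered and strongly quasipositive, and for $p\ne0$ and $q>0$ coprime,
$$\dim I^\#(S^3_{p/q}(K))=\max\{p,\ 2q(2g-1)-p\}.$$
Moreover, the symmetrized Alexander polynomial of $K$ has degree $g$, its coefficients lie in $\{0,\pm1\}$, and its constant coefficient is $\pm1$.
\end{theorem}

\begin{lemma}\label{lem:rank}
Let $K$ be nontrivial and let $n\ge0$ be even. If $\dim I^\#(S^3_n(K),\mu)\le n$, then $K$ is an instanton L-space knot and $2g(K)\le n$.
\end{lemma}
\begin{proof}
We apply the surgery triangle~\cite[Theorem 2.1]{Scaduto} to the slopes $\infty,n,n\pm1$. The bundles on $S^3$ and on $S^3_{n\pm1}(K)$ do not matter, since these are mod $2$ homology spheres. Adding $\mu$ to the bundle data interchanges the two bundles on $S^3_n(K)$, so we may use either. We obtain $\dim I^\#(S^3_{n\pm1}(K))\le n+1$. The slope $n+1$ shows that $K$ is an instanton L-space knot. For the slope $n-1$, Theorem~\ref{thm:quoted} gives $2(2g-1)-(n-1)\le n+1$, that is, $2g-1\le n$. Since $n$ is even, $2g\le n$.
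\end{proof}

\section{Perturbations along the dual knot}\label{sec:pert}

This section studies a family of perturbations on one fixed manifold. We define them in Subsection~\ref{sub:def}, compute their abelian critical values in Subsection~\ref{sub:values}, and prove a nondegeneracy criterion in Subsection~\ref{sub:MB}.

\subsection{Definition of the perturbations}\label{sub:def}
We follow~\cite{BD} and~\cite{KM1}, with an additional term on $T^3$.
\medbreak
Fix an even integer $n\ge0$. Write $Y=S^3_n(K)=M\cup V$, where $V=D^2\times S^1$, the curve $\partial D^2$ is $\mu^n\lambda$, and the circles $\{z\}\times S^1$ are parallel to $\mu$. Let $V'=D^2\times S^1\subset T^2\times S^1=T^3$. We form $Z=Y\#T^3$ away from $V$ and $V'$. Our bundle and its determinant connection are trivial outside $V\cup V'$. Over $V$ and over $V'$, they are pulled back from a bundle of degree one on $(D^2,\partial D^2)$. By~\eqref{eq:framed}, we have $D=2\dim I^\#(Y,\mu)$.

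For $A\in\cA$, the holonomy along $\{z\}\times S^1\subset V$ lies in $\SU(2)$. Denote its eigenvalues by $e^{\pm i\pi\theta_z(A)}$, with $\theta_z(A)\in[0,1]$, and define $\theta'_z(A)$ in the same way on $V'$. Fix a nonnegative $2$-form $\Omega$ of integral $1$, supported in the interior of $D^2$. For continuous functions $f,\tau\colon[0,1]\to\R$, set
$$h_{f,\tau}(A)=\int_{D^2}f(\theta_z(A))\,\Omega+\int_{D^2}\tau(\theta'_z(A))\,\Omega .$$
In the rest of this section, $f$ and $\tau$ are smooth, vanish near $0$, are constant near $1$, and satisfy $|\tau'|<1$. Then $h_{f,\tau}$ is a holonomy perturbation.

Consider a diagonal connection on $V$ whose holonomy along every circle $\{z\}\times S^1$ is $\diag(e^{i\pi t},e^{-i\pi t})$. We say that it has \emph{angle} $t$ and \emph{flux} $s\in\R$ if its trace-free curvature is the constant multiple of $\Omega$ whose integral contributes $\diag(e^{i\pi s},e^{-i\pi s})$ to the holonomy around $\partial D^2$. The determinant contributes a further factor $-1$.

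Take a path of such connections, flat on $M$ and parametrized by the angle $t$. The first variation of the Chern-Simons functional is $\frac1{4\pi^2}\int\operatorname{tr}(\dot A\wedge F_A)$, and $\operatorname{tr}\diag(i\pi,-i\pi)^2=-2\pi^2$. Hence $d\cS/dt=\pm s$, with a universal sign. Reversing the orientation of $Z$ does not change $D$, so we may assume that
\begin{equation}\label{eq:variation}
d\cS/dt=-s .
\end{equation}

The critical points of $\cS+h_{f,\tau}$ are described in~\cite{BD} and~\cite{KM1}. They are flat outside $V\cup V'$. On $V$, the function $\theta_z$ has a constant value $x$. If $x\in\{0,1\}$, the connection is projectively flat on $V$. Otherwise it is diagonal on $V$, with angle $x$ and, in accordance with~\eqref{eq:variation}, flux $f'(x)$. The same description holds on $V'$, with flux $\pm\tau'$.

\begin{lemma}\label{lem:T3}
The perturbation $h_{f,\tau}$ is good. On the summand $T^3$, every critical point restricts to one of the two projectively flat connections $B_\pm$. Their contributions to $\cS+h_{f,\tau}$ differ by $1+\tau(1)$ modulo $2$.
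\end{lemma}
\begin{proof}
Let $T^\circ=T^2\setminus\operatorname{int}D^2$. Since $|\tau'|<1$, the holonomy around $\partial T^\circ$ is never the identity. It is a commutator, so the restriction to $T^\circ$ is irreducible. The holonomy along $S^1$ commutes with this restriction and therefore equals $\pm1$. Thus the connection is projectively flat on $T^3$. It is one of the two standard connections $B_\pm$, which are distinguished by this sign and whose Chern-Simons invariants differ by $\frac12$. The perturbation takes the value $\tau(0)=0$ on $B_+$ and $\tau(1)$ on $B_-$.
\end{proof}

\begin{remark}
For $\tau=0$, each critical value $v$ is accompanied by $v+1$. We shall let $\tau$ tend to the identity function, so that these two values coalesce modulo $2$.
\end{remark}

\subsection{The abelian critical values}\label{sub:values}
Define
$$\gamma(x)=1-nx+f'(x).$$
A critical point restricts on $M$ to a representation. This representation is not central: otherwise $\mu^n\lambda$ would have holonomy $+1$, because $n$ is even, whereas projective flatness on $V$ forces $-1$. Comparing the holonomies around $\partial D^2$ gives $y+nx\equiv1+f'(x)$, that is,
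\begin{equation}\label{eq:graph}
y\equiv\gamma(x)\mod 2 .
\end{equation}

\begin{lemma}\label{lem:values}
After adding a constant to $\cS$, the following holds for all $f$ and $\tau$. Suppose that $\gamma(x)=-2j$ with $j\in\Z$. Then the critical points restricting to $\rho_x$ form two $2$-spheres in $\cA/\cG$. Modulo $2$, their critical values are
$$v=\int_0^x(\gamma(t)+2j)\,dt\qquad\text{and}\qquad v+1+\tau(1).$$
\end{lemma}
\begin{proof}
For $t\in[0,x]$, let $A_t$ be the diagonal connection on $Y$ which is flat on $M$ with holonomy $\rho_t$, and which has angle $t$ and flux $nt-1-2j$ on $V$. The two pieces match along $\partial V$. The underlying sum of line bundles has the prescribed determinant, so it can be identified with our bundle.

The flux of $A_x$ is $f'(x)$. Thus, up to gauge, $A_x$ is the unique critical connection on $Y$ extending $\rho_x$. Its stabilizer is $\operatorname{U}(1)$. Gluing it to $B_+$ or to $B_-$ therefore produces a copy of $\SU(2)/\operatorname{U}(1)=S^2$.

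The connection $A_0$ is pulled back under the map $Y\to D^2/\partial D^2=S^2$ which collapses $M$. For different $j$, the connections on $S^2$ have the same determinant, so they can be regarded as connections on the same bundle. Along a path of connections pulled back from a surface, the first variation of $\cS$ vanishes. Hence $\cS(A_0\#B_+)$ does not depend on $j$ modulo $2$, and we normalize it to be $0$. By~\eqref{eq:variation}, the value of $\cS+h_{f,\tau}$ at $A_x\#B_+$ is
$$\int_0^x(1-nt+2j)\,dt+f(x)=v.$$
The value at $A_x\#B_-$ follows from Lemma~\ref{lem:T3}.
\end{proof}

\subsection{Nondegeneracy away from the roots}\label{sub:MB}
The following criterion is the only local information about critical points that we need.

\begin{lemma}\label{lem:MB}
In Lemma~\ref{lem:values}, suppose that $x$ is not a root and that $\gamma'(x)\neq0$. Then both spheres are nondegenerate in the Morse-Bott sense.
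\end{lemma}
\begin{proof}
Write $A=A_x$. We first show that every solution $a$ of the linearized equation on $Y$ has the form $d_A\xi$. The equation says that $d_Aa$ is a pointwise multiple of $\Omega$, supported in $V$. It splits into an off-diagonal part and a diagonal part.

Let $a$ be off-diagonal. By Lemma~\ref{lem:basic}(2), after subtracting some $d_A\xi$ we may assume that $a$ vanishes on a neighborhood of $M$. Let $\partial$ be the vector field along the circles of $V$. The holonomy of the off-diagonal bundle along these circles is $e^{2\pi ix}\ne1$. So $\nabla_\partial\xi=a(\partial)$ has a unique solution on $V$, and this solution vanishes near the boundary. Subtracting $d_A\xi$, we may assume that $a(\partial)=0$. Contracting the equation with $\partial$ now gives $\nabla_\partial a=0$, whence $a=0$.

Let $a$ be diagonal. It is an ordinary $1$-form which is closed on $M$, and it varies the angle by a constant $\dot x$. Its period on $\lambda$ vanishes, so by Stokes' theorem it varies the flux by $n\dot x$. The linearized equation gives $n\dot x=f''(x)\dot x$, that is, $\gamma'(x)\dot x=0$. Hence $\dot x=0$, and $a$ is closed on $Y$ with zero period on $\mu$. It is therefore exact.

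Now let $a$ be a solution on $Z$. The perturbation on $T^3$ is constant near $B_\pm$, and $H^1(T^3;\operatorname{ad}B_\pm)=0$. So, modulo infinitesimal gauge transformations, $a$ vanishes on the summand $T^3$ and on the neck. Extend it by zero to $Y$. Then $a=d_A\xi$, where $\xi$ is parallel on the ball that was removed from $Y$. The class of $a$ is determined by the value of $\xi$ there, in $\mathfrak{su}(2)/\mathfrak{u}(1)$. The kernel of the Hessian thus has dimension at most $2$, as required.
\end{proof}

\section{Surgeries which are not instanton L-spaces}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Subsection~\ref{sub:free} locates the spectral values of a free strand, Subsection~\ref{sub:transport} compares neighboring strands, and Subsection~\ref{sub:end} concludes by counting.

\subsection{The spectral values of a free strand}\label{sub:free}
Choose an even integer $n\ge0$ with $|r-n|\le1$, and use it in Section~\ref{sec:pert}. The interval
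$$I=(0,2)\cap(r-n,\,r-n+2)$$
has length at least $1$. For $b\in I$, the line $y=b-rx$ takes even integer values at exactly $n/2$ points of $(0,1)$. They are the points $x_j(b)$ below, to which we attach the numbers $v_j(b)$:
$$x_j(b)=\frac{b+2j}{r},\qquad v_j(b)=\frac{(b+2j)^2}{2r},\qquad 0\le j<n/2 .$$
Set
$$f_b(x)=\int_0^x(b-rt-1+nt)\,dt,\qquad s_k(b)=c_k(h_{f_b,\mathrm{id}}).$$
This makes sense because $h_{f_b,\mathrm{id}}$ is a uniform limit of the good perturbations of Section~\ref{sec:pert}. For $b\le b'$, the function $f_{b'}-f_b=(b'-b)x$ takes values in $[0,b'-b]$. Lemma~\ref{lem:monotone} therefore gives
\begin{equation}\label{eq:Lipschitz}
0\le s_k(b')-s_k(b)\le b'-b .
\end{equation}

\begin{proposition}\label{prop:free}
Let $b\in I\cap\delta\Z$ be free.
\begin{enumerate}
\item For each $k$ there is a $j$ such that $s_k(b)\equiv v_j(b) \bmod 2$.
\item Suppose that $x_j(b)$ is not a root and that $v_i(b)\not\equiv v_j(b)\bmod 2$ for all $i\ne j$. Then $s_k(b)\equiv v_j(b)\bmod 2$ for at most four indices $k$.
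\end{enumerate}
\end{proposition}
\begin{proof}
For small $\eta<\eta_0$, choose a smooth function $\gamma$ on $[0,1]$ such that
\begin{itemize}
\item $\gamma(x)=1-nx$ near $0$ and near $1$, and $\gamma(x)=b-rx$ on $[\eta,1-\eta]$;
\item $0<\gamma<2$ on $[0,\eta]$, and $-n<\gamma<2-n$ on $[1-\eta,1]$.
\end{itemize}
This is possible because $b\in I$. Let $f(x)=\int_0^x(\gamma(t)-1+nt)\,dt$. Choose $\tau$ as in Section~\ref{sec:pert} with $\sup|\tau-\mathrm{id}|\le\eta$. As $\eta\to0$, the perturbation $h=h_{f,\tau}$ converges uniformly to $h_{f_b,\mathrm{id}}$, and so $c_k(h)\to s_k(b)$.

No irreducible representation of $\pi_1(M)$ satisfies~\eqref{eq:graph}. On $[\eta,1-\eta]$ this is because $b$ is free, and elsewhere it is Lemma~\ref{lem:basic}(3). So every critical point restricts to some $\rho_x$ with $\gamma(x)\in2\Z$. By the choice of $\gamma$, such an $x$ is one of the $x_j(b)$, and $\gamma'(x)=-r$. By Lemma~\ref{lem:values}, both critical values over $x_j(b)$ converge modulo $2$ to
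$$\int_0^{x_j(b)}(b+2j-rt)\,dt=v_j(b).$$
Assertion (1) now follows from Lemma~\ref{lem:spectral}(1). For (2), take an arc $U$ around $v_j(b)$ whose closure contains no other $v_i(b)$, and apply Lemmas~\ref{lem:MB} and~\ref{lem:spectral}(2) for small $\eta$.
\end{proof}

\subsection{Transport between strands}\label{sub:transport}
Call $b\in I$ \emph{resonant} if $\dist(v_i(b)-v_j(b),2\Z)\le\delta$ for some $i\neq j$.

\begin{proposition}\label{prop:transport}
Suppose that $I$ contains a closed interval $J$ of length $r/Q$ with no resonant point and no occupied point. Then $\dim I^\#(S^3_n(K),\mu)\le n$.
\end{proposition}
\begin{proof}
Since $r/Q\ge\delta$, the set $J\cap\delta\Z$ is not empty. For $b$ in this set, Proposition~\ref{prop:free}(1) and nonresonance assign to each $k$ a unique index $j=j(k,b)$ with $s_k(b)\equiv v_j(b)\bmod2$.

We claim that $j(k,b)$ does not depend on $b$. Suppose that $b$ and $b+\delta$ lie in $J\cap\delta\Z$, and let $j=j(k,b)$. By~\eqref{eq:Lipschitz}, the increment $s_k(b+\delta)-s_k(b)$ lies in $[0,\delta]$. So does $v_j(b+\delta)-v_j(b)$, because $v_j'=x_j\in(0,1)$. Hence $s_k(b+\delta)$ is within $\delta$ of $v_j(b+\delta)$ modulo $2$. Since $b+\delta$ is not resonant, $j(k,b+\delta)=j$. This proves the claim.

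Now fix $j$. Since $J$ has length $r/Q$, it contains a point $b$ with $b+2j\in(r/Q)\Z$. Both $2$ and $r/Q=(N/Q)\delta$ belong to $\delta\Z$, so $b\in\delta\Z$. The number $x_j(b)\in(0,1)$ is a multiple of $1/Q$, so it is not a root by Lemma~\ref{lem:basic}(1). By Proposition~\ref{prop:free}(2) and the claim, at most four indices $k$ are assigned to $j$. There are $n/2$ values of $j$, so $D\le2n$. We conclude with~\eqref{eq:framed}.
\end{proof}

\begin{lemma}\label{lem:resonant}
If $\delta<2/r$, then the resonant points are covered by the lifts of at most $r^2/8$ closed arcs of $\R/2\Z$, of total length at most $r^2\delta/2$.
\end{lemma}
\begin{proof}
Let $i=j+m$ with $m\ge1$, and put $u=b+2j$. Then $0<u<r-2m$, and
$$v_i(b)-v_j(b)=\frac{2m(u+m)}{r}\in\Big(\frac{2m^2}{r},\ 2m-\frac{2m^2}{r}\Big).$$
As $\delta<2/r$, this number can be within $\delta$ of an even integer $2\ell$ only if $1\le\ell\le m-1$. For each pair $(m,\ell)$, this confines $u$ to a closed interval of length $r\delta/m$, and $b\equiv u\bmod 2$. Since $m<r/2$, there are $\sum_m(m-1)\le r^2/8$ pairs. The total length is $\sum_m(m-1)r\delta/m\le r^2\delta/2$.
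\end{proof}

\subsection{Conclusion of the proof}\label{sub:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Nonzero surgeries on the unknot are instanton L-spaces, so $K$ is nontrivial. We may assume that $r>0$ and that $\nu=\nu(S^3_r(K))$ is finite. We may also assume that $Q>r^3$, since otherwise the bound is negative. Then $\delta\le r/Q$, and $\delta<2/r$: indeed $r\delta\le r^2/Q$, which is less than $1$ whether $r\ge1$ or $r<1$.

Remove from $I$ the arcs of Lemma~\ref{lem:resonant} and the occupied points. By Lemma~\ref{lem:occupied}, what remains consists of at most $r^2/8+2\nu+1$ intervals, of total length at least $1-r^2\delta/2$.

Suppose that one of these intervals is longer than $r/Q$. By Proposition~\ref{prop:transport} and Lemma~\ref{lem:rank}, $K$ is then an instanton L-space knot with $2g(K)-1\le n-1\le r$. By Theorem~\ref{thm:quoted}, $S^3_r(K)$ is an instanton L-space, contrary to our hypothesis. Therefore
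$$1-\frac{r^3}{2Q}\ \le\ 1-\frac{r^2\delta}{2}\ \le\ \Big(\frac{r^2}{8}+2\nu+1\Big)\frac rQ .$$
This gives $Q/r\le\frac58r^2+2\nu+1$, and the theorem follows.
\end{proof}

Corollary~\ref{cor:main} follows from Theorems~\ref{thm:main} and~\ref{thm:quoted}.

\section{The Casson-Lin invariant and L-space surgeries}\label{sec:CL}

In Subsection~\ref{sub:local} we localize the Casson-Lin invariant between two free strands. In Subsection~\ref{sub:final} we deduce Theorems~\ref{thm:Lspace} and~\ref{thm:uniform}.

\subsection{Localizing the Casson-Lin invariant}\label{sub:local}
We use the construction of~\cite{HK}; see also~\cite[Sections 3 and 6]{BC}.
\medbreak
Let $X$ be the space of conjugacy classes of irreducible representations of $\pi_1(M)$, and let $X_x\subset X$ be the subset with first coordinate $x$. A braid presentation of $K$ exhibits $X_x$ as the intersection of two oriented half-dimensional submanifolds of an oriented manifold. These data form a smooth family over $x\in(0,1)$. If $x$ is not a root, then $X_x$ is compact, and the intersection number is
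\begin{equation}\label{eq:CL}
h_K(x)=\pm\tfrac12\sigma_K(e^{2\pi ix}),
\end{equation}
where the sign depends only on conventions~\cite{Herald,HK}.

Let $W\subset X$ be open and closed. Let $P_W$ be the set of $x$ such that $\rho_x$ is a limit of representations in $W$. By Lemma~\ref{lem:basic}(2), it consists of roots. The representation space is compact, so the map $x\colon W\to(0,1)$ is proper over the complement of $P_W$. For $x\notin P_W$, we can therefore form the local intersection number $h_W(x)$ along $W\cap X_x$. By homotopy invariance, $h_W$ is locally constant on $(0,1)\setminus P_W$. It vanishes near $0$ and $1$ by Lemma~\ref{lem:basic}(3). Away from the roots, $h_K=h_W+h_{X\setminus W}$.

\begin{proposition}\label{prop:jump}
Suppose that $\sigma_K(e^{2\pi ix})$ takes different values on the two sides of a root $x_0$. Let $0<d\le1$ be such that $\dist(r(x-x_0),2\Z)\ge d$ for every root $x\neq x_0$. Then
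$$\nu(S^3_r(K))\ge\frac{qd}{4}-\frac12 .$$
\end{proposition}
\begin{proof}
Suppose that there are free points $b\in(rx_0-d,rx_0)$ and $b'\in(rx_0,rx_0+d)$. Then
$$W=\{\rho\in X\mid y+rx\in(b,b')+2\Z\}$$
is open and closed in $X$. The function $y+rx$ takes the value $rx$ at $\rho_x$, and it is continuous there. Hence $P_W\subset\{x_0\}$ and $x_0\notin P_{X\setminus W}$. The first fact shows that $h_W$ vanishes on both $(0,x_0)$ and $(x_0,1)$. The second shows that $h_{X\setminus W}$ is constant near $x_0$. So $h_K$ does not jump at $x_0$, contradicting~\eqref{eq:CL}.

Consequently, all points of $\delta\Z$ in one of the two open intervals are occupied. There are at least $d/\delta-1\ge qd/2-1$ of them, and they are distinct modulo $2$. We conclude with Lemma~\ref{lem:occupied}.
\end{proof}

\subsection{Bounds that are uniform in the knot}\label{sub:final}
The next lemma supplies a jump. That Alexander polynomials of this shape have a zero of odd order on the unit circle was observed by Liu~\cite{Liu}; we include a short argument.

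\begin{lemma}\label{lem:sign}
The signature function of a nontrivial instanton L-space knot jumps at some root.
\end{lemma}
\begin{proof}
Write $\Delta_K(e^{i\theta})=a_0+2\sum_{k=1}^ga_k\cos k\theta$. By Theorem~\ref{thm:quoted}, $|a_0|=|a_g|=1$. The average of this function over the points $\theta+2\pi l/g$, for $0\le l<g$, is $a_0+2a_g\cos g\theta$, which is negative for some $\theta$. Thus $\Delta_K(\omega)<0$ for some $\omega\in S^1$, and then $\sigma_K(\omega)\equiv2\bmod4$. On the other hand, $\sigma_K$ vanishes near $1$ and is constant between consecutive roots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lspace}]
Only finitely many symmetric Laurent polynomials of degree $g$ have all their coefficients in $\{0,\pm1\}$. Let $E_g$ be the finite set of nonzero differences $x-x'$, where $x,x'\in(0,1)$ and $e^{2\pi ix},e^{2\pi ix'}$ are zeros of one of these polynomials. Set
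$$F_g=\{2m/e\mid m\in\Z,\ e\in E_g\},\qquad c_g=\tfrac14\min\{|e|\mid e\in E_g\}.$$
The set $F_g$ is closed and discrete, and $4c_g<1$.

Let $x_0$ be a root given by Lemma~\ref{lem:sign}. For any other root $x$, the difference $e=x-x_0$ lies in $E_g$, and
$$\dist(re,2\Z)=|e|\min_{m\in\Z}|r-2m/e|\ge4c_g\dist(r,F_g).$$
If $r\in F_g$, there is nothing to prove. Otherwise we apply Proposition~\ref{prop:jump} with $d=4c_g\min\{1,\dist(r,F_g)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Define
$$F=\bigcup_{g\ge1}\{t\in F_g\mid |t|\ge2g-1\}.$$
This set is symmetric about $0$ and meets every bounded interval in a finite set. Let $r_i=p_i/q_i$ converge to $r_\infty\notin F$. The slopes are distinct and bounded, so $q_i\to\infty$. It suffices to show that every subsequence has a further subsequence along which $\nu(S^3_{r_i}(K_i))\to\infty$. Passing to a subsequence and to mirrors, we may assume that all $r_i$ are positive.

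If infinitely many of the manifolds $S^3_{r_i}(K_i)$ are not instanton L-spaces, we apply Theorem~\ref{thm:main}. Otherwise, for large $i$, the knot $K_i$ is an instanton L-space knot with $2g(K_i)-1\le r_i$, by Theorem~\ref{thm:quoted}. The genera are then bounded, so we may assume that they all equal some $g$. Now $r_\infty\ge2g-1$, and hence $r_\infty\notin F_g$. So $\dist(r_i,F_g)$ is bounded away from zero for large $i$, and Theorem~\ref{thm:Lspace} finishes the proof.
\end{proof}

\end{document}
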